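# Persistent Non-Smooth Invariant Tori in QP-Time-Dependent Hamiltonian Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a KAM torus can lose its analyticity without being destroyed, and that this can happen on an open set of real-analytic Hamiltonians. The systems have the form $\frac12p^2+sV(x,\varphi)$, with one degree of freedom and quasi-periodic (QP) dependence on time. We construct an algebraic Diophantine frequency and an open set of potentials $V$ for which the torus of that frequency exists for every $s\in[0,1]$. It is analytic for small $s$, while for $s$ near $1$ its conjugacy to the linear flow is a singular homeomorphism. Hence non-smooth tori need not be confined to a critical surface. The proof builds a trapping region for a renormalization scheme, away from the integrable fixed point, and uses no computer assistance.

## 1. Introduction

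KAM theory shows that Diophantine invariant tori survive small perturbations. Its a-posteriori version [LGJV] removes the need to be close to an integrable system, since it produces a true torus from any sufficiently accurate, non-degenerate approximate one. Calleja, Haro and Porras [CHP] gave such a theorem for QP-time-dependent Hamiltonians, motivated by celestial mechanics and by transport barriers in plasmas.

With these theorems a torus can be continued until it stops being analytic. That moment is detected by the blow-up of Sobolev norms [CL]. For applications one wants to know whether the torus, and the barrier it provides, disappears at the same moment.

The accepted picture says that it does. It goes back to Greene [Gr], Escande and Doveil [ED] and MacKay [Ma]; see the survey [CJ]. For a fixed frequency, a *critical surface* separates the systems with an analytic torus from those with no torus, and non-smooth tori occur only on that surface. The evidence for the standard map is strong. The golden circle is analytic at the parameter $0.9716$ [FHL], and there is no rotational invariant circle at $0.9718$ [J]. Koch [K2, K3] proved, with computer assistance, that non-differentiable golden tori exist on the strong stable manifold of a renormalization fixed point.

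With three frequencies the numerical picture is more complicated [ACS, BC], but it is still interpreted in terms of two phases and a surface between them. Recent work such as [W] studies non-differentiable invariant graphs of smooth twist maps. We know of no earlier open set of analytic Hamiltonians with non-smooth tori of a fixed Diophantine frequency.

In this paper we construct such an open set. Thus there can be a third phase, in which the torus is persistent and blocks transport although no analytic or smooth KAM theorem can detect it. Our example needs a very large number of external frequencies, and it leaves the case of periodic forcing open.

The mechanism is as follows. A wave $A\,e^{\mathrm i(mx+\delta t)}$ is weak when $m^2|A|/\delta^2$ is small. Weak waves whose frequencies almost cancel generate a much slower wave, which can be as strong as its parents. We choose the frequency vector so that a finite list of these interactions repeats at every scale and dominates all the others. If each new amplitude were a monomial in the old ones, the cascade would be unstable. We arrange that one wave is generated along two competing routes, with amplitude $A_1Z+A_3Z|Z|^2$ and $A_1A_3<0$. Every feedback loop passes through this *limiter*, and the cascade is tuned to the critical point of the cubic. Small changes in the amplitudes are then erased.

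Two tools are borrowed. The elimination of non-resonant modes follows Koch [K1], and the tree formula is the usual one for Lindstedt series [E, Ga]. The idea that a critical torus is governed by a sparse family of resonant terms appears heuristically in [ED, GGM].

The paper is organized as follows. Section 2 contains the notation and two elementary lemmas, and Section 3 states the theorem. In Section 4 we construct the frequency and control its resonances. Section 5 describes the renormalization scheme, estimates one step and proves convergence. The appendix lists the constants in the order in which they are chosen.

## 2. Background and elementary constructions

### 2.1. Basic notation

We write $\mathbb T=\mathbb R/2\pi\mathbb Z$, $d=\ell+1$ and $\phi=(x,\varphi)\in\mathbb T\times\mathbb T^\ell$. For an integer vector or polynomial, $|\cdot|$ is the sum of the absolute values of the coefficients. The Banach space $\mathcal A_\rho$ consists of the real functions $V=\sum V_ke^{\mathrm ik\cdot\phi}$ with $\sum|V_k|e^{\rho|k|}<\infty$.

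### 2.2. QP Hamiltonian systems and invariant tori

Consider the system
$$\dot x=p,\qquad \dot p=-s\,\partial_xV(x,\varphi),\qquad\dot\varphi=\alpha. \tag{2.1}$$
Let $\Omega=(\omega,\alpha)$ be rationally independent. An *invariant torus of frequency $\Omega$* is a map $K=(K_x,K_p)$ such that $K_x(\theta,\varphi)-\theta$ and $K_p$ are continuous functions on $\mathbb T^d$, and every curve $t\mapsto K(\theta+\omega t,\varphi+\alpha t)$ solves (2.1).

**Lemma 2.1.** *Two invariant tori of frequency $\Omega$ differ by a translation of $\theta$.*

*Proof.* This is the classical sliding argument. Take the least $\theta_0$ such that $\tilde K_x(\theta+\theta_0,\varphi)\ge K_x(\theta,\varphi)$ everywhere. Equality holds at some point. The two solutions through that point are tangent, so they coincide. The linear flow is minimal, hence equality holds everywhere. ∎

### 2.3. Resonant interactions

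A *wave* is a pair $(\delta,m)$, consisting of a frequency and a wave number. Take a list of $n$ waves in which the wave labelled $e$ occurs $n_e$ times. The list is *admissible* if its frequencies add up to zero and those of no proper sublist do. Its *tree coefficient* is
$$T=\frac1{\prod_e n_e!}\sum_{\text{trees}}\ \prod_{\text{edges }\{i,j\}}\frac{-m_im_j}{\delta_{ij}^2}.$$
The sum runs over the trees on the $n$ members of the list, and $\delta_{ij}$ is the total frequency on one side of the edge. We use two properties.

**(T1)** $T$ is homogeneous of degree $2(n-1)$ in the wave numbers. If they are all positive, every term has sign $(-1)^{n-1}$.

**(T2)** Suppose that one wave $(\delta,m)$ has $\delta\to0$, while the others tend to an admissible list with coefficient $T_0$ and total wave number $m_0$. Then $\delta^2T\to-mm_0T_0$. For two copies of $(\delta,-1)$, one has $\delta^4T\to\frac14m_0(2m_0-1)T_0$. Indeed, the most singular trees are those in which the slow waves hang from a tree on the others.

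To interpret $T$, consider polynomials in variables $Y_e$, modulo the $Y_e^{n_e+1}$, with coefficients analytic in $p$. We regard $Y_e$ as $e^{\mathrm i(m_ex+\delta_et)}$, which defines Poisson brackets and time-dependent Lie transforms. Put $Y=\prod Y_e^{n_e}$, and mark a non-empty set of labels.

**Lemma 2.2.** *Suppose that Lie transforms, generated by polynomials without constant term, take $\frac12p^2+\sum A_eY_e+AY$ to $\frac12p^2+f^+$. Suppose that every monomial of $f^+$ other than $Y$ that contains a marked variable has coefficient $O(p^n)$. Then the coefficient of $Y$ in $f^+$ equals $A+T\prod A_e^{n_e}$ at $p=0$.*

*Proof.* Let $\xi,p$ be polynomials in the $Y_e$ without constant term. Let $\mathcal S(\xi,p)$ be the coefficient of $Y$ in $p\,\partial_t\xi-H(Y_ee^{\mathrm im_e\xi},p)$. It does not depend on the $Y$-coefficients of $\xi$ and $p$. By admissibility it has exactly one critical point in the other coefficients, found by induction on the degree.

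A Lie transform changes $p\,\partial_t\xi-H$ by a time derivative. This has no $Y$-coefficient, because the total frequency is zero. So the critical value is invariant.

For the first Hamiltonian, the tree expansion of the critical value gives $-A-T\prod A_e^{n_e}$. For the second, the critical point contains no marked variable, so the critical value is minus the coefficient of $Y$ at $p=0$. ∎

## 3. Invariant tori beyond the breakdown of analyticity

**Theorem 3.1.** *There exist an integer $\ell$, a vector $\Omega=(\omega,\alpha)\in\mathbb R^{1+\ell}$ with algebraic entries satisfying*
$$|k\cdot\Omega|\ge\gamma_0|k|^{-\ell}\qquad(k\ne0)$$
*for some $\gamma_0>0$, a width $\rho>0$, and an open ball $\mathcal U\subset\mathcal A_\rho$ centred at a trigonometric polynomial, such that the following holds for every $V\in\mathcal U$.*

1. *For every $s\in[0,1]$, system (2.1) has an invariant torus $K$ of frequency $\Omega$, unique up to translation. Each map $\theta\mapsto K_x(\theta,\varphi)$ is an increasing homeomorphism. The torus is the graph of a continuous function $p(x,\varphi)$ that is Lipschitz in $x$.*
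2. *For small $s$, $K$ is real-analytic.*
3. *For $s$ close to $1$, $\partial_\theta K_x=0$ almost everywhere.*

**Remark 3.2.** In case (3), the invariant measure of the torus is singular with respect to $dx\,d\varphi$, and $K$ does not belong to $W^{1,1}$. By uniqueness there is no $C^1$ torus of frequency $\Omega$, so no approximate torus of that frequency and homotopy class satisfies the hypotheses of an a-posteriori KAM theorem. Nevertheless the graph separates the phase space, and it survives every small perturbation in $\mathcal A_\rho$.

**Remark 3.3.** Along each ray $sV$, analyticity is lost at some $s<1$ while the torus continues to exist. This is consistent with [CL], which locates the loss of analyticity. It shows that this loss cannot in general be identified with the destruction of the torus.

## 4. Some lemmas to control the resonances

### 4.1. The limiter

Let $r\in\{30,31\}$, and let $E=\mathbb Z^r$ have a basis of *letters* $e_1,\dots,e_r$. Each letter has a pattern in $\mathbb Z^4$ and a weight $w(e_i)$, where $N\gg w_0\gg1$ are integers.

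| letters | pattern | weight |
|---|---|---|
| $e_1,\dots,e_{12}$ | the twelve permutations of $(2,-1,0,0)$ | $N$ |
| $e_{13},\dots,e_{24}$ | the same twelve vectors | $N$ |
| $e_{25},\dots,e_{r-5}$ | $(1,-1,0,1)$ | $w_0$ |
| $e_{r-4}$ | $(-1,2,0,0)$ | $w_0$ |
| $e_{r-3}$ | $(0,0,0,0)$ | $50N$ |
| $e_{r-2}$ | $(0,2,-1,0)$ | $w_0$ |
| $e_{r-1}$ | $(0,1,1,-1)$ | $w_0$ |
| $e_r$ | $(0,0,2,-1)$ | $w_0$ |

For $1\le i\le4$, let $u_i\in E$ have as coefficients the $i$-th entries of the patterns. In each non-zero pattern the positive entries add up to $2$ and the negative ones to $-1$. Hence $u_0=u_1+u_2+u_3+u_4$ is the sum of all letters except $e_{r-3}$.

Put $u_*=u_2+u_3+2u_4$. Let $u_5$ be the part of $u_*$ on $e_1,\dots,e_{12}$, minus $e_{r-3}$, and let $u_6=u_*-u_5$. Each of $u_0,\dots,u_6$ has positive coefficient sum, some coefficient equal to $1$, and no coefficient below $-2$. Define
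$$b_i=e_i\quad(i\le r-5),\qquad(b_{r-4},\dots,b_r)=(u_1,u_5,u_6,u_2,u_0).$$
The table shows that $b_i=\sum_jU_{ij}e_j$, where **$U$ is lower triangular with diagonal entries $\pm1$**. The last five $b_i$ form a basis of $B=\mathbb Zu_1\oplus\dots\oplus\mathbb Zu_5$.

Let $\|\cdot\|_E$ be the weighted $\ell^1$ norm, and put $g=\frac23\|u_0\|_E$. The *cost* of $\pm u_i$, for $0\le i\le6$, is $w(u_i)=\|u_i\|_E-g$. Any other non-zero $b\in B$ has cost $\|b\|_E-g-1$. As $N\to\infty$, up to bounded errors,
$$g=16N,\qquad w(u_1)=\dots=w(u_4)=2N,\qquad w(u_5)=w(u_6)=54N.$$
Since $\sum_1^4\|u_i\|_E=3\|u_0\|_E$, we have exactly
$$w(u_0)=w(u_1)+\dots+w(u_4)=g/2. \tag{4.1}$$
Let $\|b\|_B$ be the least total cost of a decomposition of $b$ as a sum in $B$.

**Lemma 4.1.** *For large $N$:*

*(a) The only cheapest decompositions of $u_0,\dots,u_6$ are the trivial ones and $u_0=u_1+\dots+u_4$.*

*(b) $\|b\|_B\ge\|b\|_E/10$.*

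*(c) If $i\in\{1,2,5,6\}$ and $n\ne0$, then $\|u_i+nu_0\|_B\ge w(u_i)+|n|+1$. If $|n|\ge2$, then $\|nu_0\|_B\ge w(u_0)+|n|$.*

*Proof.* For $y\in\mathbb Z^4$ put $\mathsf n(y)=\sum_{i\ne j}|2y_i-y_j|$. A pair $\{i,j\}$ contributes at least $|y_i|+|y_j|$, and three times that amount if $y_iy_j\le0$. So $\mathsf n(y)\ge(3+2k)|y|$ if $y$ has $k$ zero entries, and $\mathsf n(y)\ge24$ if its entries are $\pm1$ with both signs present. Therefore
$$\mathsf n(y)\ge8+\tfrac65|y|$$
unless $\pm y$ is zero, a unit vector or $(1,1,1,1)$. It follows that every non-zero $b\in B$ has $\|b\|_E\ge18N$, which gives (b).

Call a summand *large* if it involves $e_{r-3}$. By the last inequality, a decomposition of $\sum y_iu_i$ without large summands costs at least $\sum|y_i|w(u_i)$. Equality requires that it use only $\pm u_0,\dots,\pm u_4$, without cancellation. A decomposition with two large summands costs at least $68N-O(1)$.

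Now consider a decomposition of $u_5+nu_0$ with exactly one large summand, $u_5+\sum y_iu_i$. Put $y_*=(0,1,1,2)$. The first 24 letters contribute
$$N\big(\mathsf n(y_*+y)+\mathsf n(y)\big)\ge N\,\mathsf n(y_*)=20N$$
to its norm, so it costs at least $w(u_5)-O(1)$. Any further summand adds at least $2N-O(1)$. If there is none, then $y=(n,n,n,n)$, and a pattern that vanishes on $y_*$ adds $2|n|N$. The same argument applies to $u_6$.

This proves (a), and it proves (c) for $|n|<100$. For $|n|\ge100$, (c) follows from (b). ∎

Given positive numbers $h_1,\dots,h_{r-1}$, give each letter the wave number $1$. Give it the frequency determined by $\delta(e_i)=-h_i$ for $i\le r-5$ and $\delta|_B=0$. Each $u_i$ then becomes a list of waves, a negative coefficient standing for copies of the opposite wave.

We also consider a list of four waves $\hat u_1,\dots,\hat u_4$. Their wave numbers are the coefficient sums of $u_1,\dots,u_4$. Their frequencies come from the linear form on $B$ that equals $-h_i$ at $b_i$ for $r-4\le i<r$ and vanishes at $u_0$.

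**Lemma 4.2.** *One can choose $r$ and positive integers $h_i$ so that these eight lists are admissible, their tree coefficients are non-zero, and $T(u_0)$ and $T(\hat u_1,\dots,\hat u_4)\prod_{i=1}^4T(u_i)$ have opposite signs.*

*Proof.* For $1\le i\le6$, the only real combinations of $u_1,\dots,u_5$ supported on the letters of $u_i$ are the multiples of $u_i$. This is read off from the first 24 letters and $e_{r-3}$. So, as the $h_j$ range over the reals, the frequencies of those letters fill the hyperplane $\delta(u_i)=0$.

On this hyperplane $T(u_i)$ is a well-defined rational function, since $u_i$ is primitive. It is not zero. Indeed, the positive part of $u_i$ is primitive and has non-zero coefficient by (T1), and the negative letters can be added one at a time by (T2).

By Lemma 4.1(a), no proper partial sum of the letters of $u_0$ lies in $B$. Hence $u_0$ is admissible for generic $h$, as is the list of four waves. Property (T1) applies to both.

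Take $r=30$ and a generic $h$. If the signs are not opposite, pass to $r=31$ and give the additional letter a very small frequency. By (T2) this reverses the signs of $T(u_0)$, $T(u_1)$ and $T(u_4)$, and preserves those of the other three coefficients being compared. Finally, perturb $h$ to a generic rational vector and clear denominators. ∎

### 4.2. Words and resonances

Let $\hat B=\{\hat b:b\in B\}$ be a separate copy of $B$, and set
$$F_0=\mathbb Zc\oplus\mathbb Za_1\oplus\dots\oplus\mathbb Za_r\oplus E\oplus\hat B,\qquad F=F_0[z,z^{-1}].$$
The displayed summands are *blocks*, and $c$ is the *clock*. The *atoms* are $c$, the $a_i$, the $e_i$ and $\hat u_0,\dots,\hat u_6$. An element $v=\sum_jv(j)z^j$ of $F$ is a *word*, and $j$ is a *site*. Words will label Fourier modes, with larger sites corresponding to slower modes.

Take integers $D'\gg D\gg N$, and put
$$\lambda=D'^{\,3},\qquad P=1+\lambda z,\qquad D_i=D+w(e_i)-2w_0\sum_j|(U^{-1})_{ij}|.$$
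Let $W_i$, for $i\le r$, be a sum of $D_i$ monomials $z^j$. Let $W_i'$, for $i<r$, be $h_i$ plus a sum of $D'$ monomials $z^j$. All these exponents are distinct powers of $2$. The $W_i$ are chosen before $D'$, and $W_1$ contains $z+z^2$. Let $R$ exceed all the degrees.

Define a $\mathbb Z[z,z^{-1}]$-linear map $M:F\to F$ by
$$\begin{aligned}
Ma_1&=Pc, & Me_i&=\textstyle\sum_j(U^{-1})_{ij}a_j+W_ic,\\
M\hat b&=b, & Ma_{i+1}&=b_i+W_i'c\quad(i\le r-5),\\
Mc&=\hat u_0, & Ma_{i+1}&=\hat b_i+W_i'c\quad(r-4\le i<r).
\end{aligned}$$
The word $M\gamma$ is the resonance that will generate the atom $\gamma$.

Put $q=2r+5$, and let $\mathbf s_1,\dots,\mathbf s_{q+1}$ be the ordered basis
$$a_1,b_1,\dots,a_{r-5},b_{r-5},\ a_{r-4},b_{r-4},\hat b_{r-4},\dots,a_r,b_r,\hat b_r,\ c.$$
We write $v=\sum v_l\mathbf s_l$, $v_c=v_{q+1}$ and $|v|=\sum|v_l|$. In this basis
$$M\mathbf s_1=Q_0c,\qquad M\mathbf s_{l+1}=\mathbf s_l+Q_lc, \tag{4.2}$$
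where $Q_0=P$ and every other $Q_l$ is $0$, some $W_i'$, or some $\sum_jU_{ij}W_j$.

Define the *limit frequency*
$$\bar\delta(v)=\Big(v_c-\sum_{l=1}^qQ_lv_l\Big)(-1/\lambda).$$
Division by $P$ shows that $\ker\bar\delta=MF$. It also shows that if $My$ is supported in $[0,J]$, then $y$ is supported in $[0,J+R]$.

**Weights.** Set $w(c)=1$ and $w(\hat u_i)=w(u_i)$. For a parameter $\eta\in[0,1]$, define $w(a_j)$ by the triangular system
$$\sum_j|(U^{-1})_{ij}|\,\big(w(a_j)-2w_0\big)=\eta\qquad(1\le i\le r).$$
For a word in one block other than the clock, let $\|v\|$ be the sum over sites of $w(a_j)|\cdot|$, $\|\cdot\|_E$ or $\|\cdot\|_B$, as appropriate. To deal with long words we need a second norm,
$$\langle v\rangle=C_0\sum_{l\le q}(q+1-l)|v_l|.$$
We take $w_0\gg C_0\gg1$, so that $\langle v\rangle\le\|v\|$. With $C_1\gg N$, define
$$\nu_0(v)=\sum_{\text{blocks}\ne\mathbb Zc}\min\big(\|v^{\rm block}\|,\ C_1+\langle v^{\rm block}\rangle\big),\qquad
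\nu(v)=|v_c|+\frac1R\sum_I\nu_0(v|_I).$$
Here $I$ runs over all *windows*, that is, all intervals of $R$ consecutive sites. The following properties are immediate.

**(N1)** $\nu$ is even and subadditive. It is unchanged when each block is translated separately. On atoms, $\nu(\gamma)=w(\gamma)$.

**(N2)** Deleting a non-zero block at one site lowers $\nu$ by at least $1$.

**(N3)** Split $v=v'+v''$ into the sites $<J$ and $\ge J$. Then $\nu(v')+\nu(v'')\le\nu(v)+qC_1$. The last term can be omitted if $v$ vanishes on $[J,J+R)$.

The *gain* of an atom is $g_\gamma=\nu(M\gamma)-w(\gamma)$. It depends only on the block:
$$g_{a_1}=\lambda+O(1),\quad g_{a_i}=D'+O(1)\ \ (i\ge2),\quad g_{e_i}=D+\eta,\quad g_{\hat u_i}=g,\quad g_c=\tfrac g2-1.$$
The errors are independent of $D$ and $D'$. Let $g(y)$ be the largest gain among the blocks in which $y$ is non-zero.

### 4.3. Control of the unwanted resonances

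The next lemma says that every resonance other than the words $M\gamma$ is too weak to compete with them.

**Lemma 4.3.** *There is $\vartheta>0$ such that, if $y\ne0$ is not of the form $\pm z^j\gamma$ with $\gamma$ an atom, then*
$$\nu(My)\ge\nu(y)+g(y)+\vartheta|y|.$$

*Proof.* The function $\nu$ is the average of $|v_c|+\sum_I\nu_0(v|_I)$ over the $R$ partitions of $\mathbb Z$ into windows. So we may fix one partition.

Let $S$ be $M$ followed by deletion of the clock component. It preserves sites. Writing $y_I=y|_I$, we must bound from below
$$\Sigma=|(My)_c|+\sum_Id_I,\qquad d_I=\nu_0(Sy_I)-\nu_0(y_I)-|(y_I)_c|.$$
By (4.2), $S$ shifts the basis $\mathbf s_l$. Since $\langle v\rangle\le\nu_0(v)\le\langle v\rangle+qC_1$, we get
$$d_I\ge(C_0-1)|y_I|-C_0(q+1)|(y_I)_1|-qC_1. \tag{4.3}$$

Call the atoms $a_i$ and $e_i$ *long*. Write the corresponding components of $y$, without cancellation, as a sum of $k$ *long terms* $\pm z^j\gamma$. Each contributes $\pm z^jW_\gamma$ to $(My)_c$, where $W_\gamma$ is $P$, a $W_i$ or a $W_i'$. Note that $W_\gamma(1)\ge D/2$ and $g_\gamma=W_\gamma(1)+O(1)$.

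*Step 1: $\Sigma\ge g(y)+1$ when $k\le1$.* Let $y'\ne0$ be a word in the block $\hat B$. Then
$$\nu_0(Sy')\ge\nu_0(y')+g,$$
with an additional $1$ unless $y'$ is a signed translate of an atom. If $\nu_0(Sy')$ is attained by $\|\cdot\|$, this is the definition of the costs. Otherwise $|y'|$ is large, because $C_1\gg N$, and we use $\langle Sy'\rangle=\langle y'\rangle+C_0|y'|$. Since $g>2N+1$, subadditivity also gives
$$\nu_0(Sy'\pm z^je_i)\ge\nu_0(y')+w(e_i)+1\qquad(i\le r-5).$$

Let $y''\ne0$ be a clock word. Lemma 4.1(c) gives $\nu_0(Sy'')\ge|y''|+g_c$, with an additional $1$ unless $|y''|=1$. It also gives
$$\nu_0(Sy''\pm z^j\hat b_i)\ge|y''|+w(\hat b_i)+1\qquad(r-4\le i<r).$$
In both cases the second branch of the minimum is at least $C_1+|y''|$, so it causes no difficulty.

Consequently, a non-empty window without long terms has $d_I\ge g(y_I)$, with an additional $1$ unless $y_I$ is a signed translate of an atom. A window with one long term has $d_I\ge g_\gamma-W_\gamma(1)$, with an additional $1$ if it contains anything else. Summing over the windows proves the claim.

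*Step 2: the case $k\ge2$.* Define the overlap of two polynomials with non-negative coefficients as the sum of the coefficientwise minima. Non-zero differences of powers of $2$ are all distinct. Hence two different polynomials $z^jW_\gamma$ have overlap at most $h=1+2\max h_i$.

For non-negative numbers $\xi_i$ and any choice of signs,
$$\Big|\sum\pm\xi_i\Big|\ge\sum_i\Big(\xi_i-\sum_{j\text{ of opposite sign}}\min(\xi_i,\xi_j)\Big)^+ .$$
Indeed, a positive term on the right forces $\xi_i$ to exceed the sum of all the numbers of opposite sign.

Suppose that $n$ windows contain long terms. In each of them select the two long terms with largest $W_\gamma(1)$, or the only one. Any long term overlaps at most six selected ones. Applying the last inequality at each site gives
$$|(My)_c|+6hk\ge\sum_{\rm selected}W_\gamma(1)\ge\max W_\gamma(1)+nD/4, \tag{4.4}$$
where the maximum is over the long terms of $y$.

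Let $k_0=|y_1|$ be the number of terms with $\gamma=a_1$. If $k_0\le1$, we use (4.4) as it stands. If $k_0\ge2$, its middle sum is at least $2\lambda+(n-2)D/2$. We also have
$$|(My)_c|+2D'(k-k_0)\ge|Py_1|\ge(\lambda-1)k_0.$$
Combining these two bounds with weights $1-\lambda^{-1/2}$ and $\lambda^{-1/2}$ gives
$$|(My)_c|+(6h+1)(k-k_0)\ge\tfrac32\lambda+\tfrac14nD+\tfrac12\sqrt\lambda\,k_0.$$

In either case, add (4.3) over the $n$ windows. The number $k$ is at most $\sum|y_I|$ times a constant depending only on $U$, so $C_0$ absorbs the terms in $k$. The term $nD/4$ absorbs $nqC_1$ and the remaining constants. Thus $|(My)_c|$ and these windows together contribute at least $g(y)+1+\sum|y_I|$. The other windows have $d_I\ge0$.

*Step 3: the linear margin.* A non-empty window without long terms has $d_I\ge1$ by Step 1, and $d_I\ge|y_I|-qC_1$ by (4.3). So $d_I\ge\vartheta'|y_I|$ for some $\vartheta'>0$. Using (4.3) if $k=1$ and Step 2 if $k\ge2$, we obtain $\Sigma\ge\vartheta'|y|-C$. The gains are bounded, so $\Sigma-g(y)\ge\max(1,\vartheta'|y|-C')\ge\vartheta|y|$. ∎

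Call $v'$ a *part* of $v$ if $\nu(v')+\nu(v-v')=\nu(v)$.

**Corollary 4.4.** *For an atom $\gamma\ne c$, write $M\gamma=\sum_iz^{j_i}\gamma_i$ with signed atoms $\gamma_i$, as in the definition of $M$. Its parts are the partial sums. The parts of $Mc$ are the partial sums of $\hat u_1+\dots+\hat u_4$. No part other than $0$ and $M\gamma$ has limit frequency zero.*

*Proof.* By (N2), the non-clock components of a part lie at site $0$. They weigh less than $C_1$, so the first two statements follow from Lemma 4.1(a).

Suppose that $My'$ and $My''$ are complementary non-zero parts. Then $y'+y''=\gamma$, and Lemma 4.3 together with the definition of the gains gives $\nu(M\gamma)\ge w(\gamma)+g(y')+g(y'')>w(\gamma)+g_\gamma$. This is a contradiction. ∎

### 4.4. The frequency vector

Let $\eta$ be rational, let $j_0\in\mathbb Z$, and let $L$ be a large multiple of the denominators of the gains. The *delay* of a block is $L_\gamma=g_\gamma L$, except that $L_{a_1}=g_{a_1}L+j_0$. Let $\Delta:F\to F$ multiply each block by $z^{L_\gamma}$.

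Let $d_l$ and $G_l$ be the sums of the delays and of the gains of $\mathbf s_{l+1},\dots,\mathbf s_{q+1}$. Put $d=d_0$ and
$$\mathcal P(z)=z^d-\sum_{l=0}^qQ_l(z)z^{d-d_l}.$$
Every non-zero $Q_l$ has $Q_l(1)>0$, because the rows of $U$ have positive sums and $D$ is large. Define $\sigma>0$ by $\sum_lQ_l(1)e^{-\sigma G_l}=1$.

The last non-zero $Q_l$ is $Q_*=\sum_{i\ne r-3}W_i$, and its $G_l$ is $G_*=D+\eta+g+g_c$. All other non-zero $Q_l$ have $G_l\ge D'/2$. Hence, as $D'\to\infty$,
$$\sigma=G_*^{-1}\log Q_*(1)+o(1). \tag{4.5}$$

**Lemma 4.5.** *For large $D'$ and then large $L$, the polynomial $\mathcal P$ is irreducible. It has exactly one root $\zeta$ in the closed unit disc, and $\zeta=-1/\lambda+O(\lambda^{-2L})$. It has a simple root $\mu>1$ that exceeds all other roots in modulus, and $\mu^L\to e^\sigma$.*

*Proof.* The term $\lambda z$ dominates all the others on $|z|=1$ and on $|z|=2/\lambda$. Rouché's theorem and the equation $\mathcal P(\zeta)=0$ give the statements on $\zeta$. Since $\mathcal P(0)=-1$, every non-constant monic integer factor has a root in the closed disc. Hence $\mathcal P$ is irreducible.

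Write the equation as $1=\sum Q_l(z)z^{-d_l}$. Substituting $z=e^{t/L}$ gives a simple root $\mu$ with $\mu^L\to e^\sigma$. On bounded sets of $t\ge0$, the right side is decreasing for large $L$.

Let $z=|z|e^{\mathrm i\psi}$, with $|\psi|\le\pi$, be a root with $|z|\ge\mu$. The equation shows that $|z|^L$ is bounded. Since $Q_*$ has non-negative coefficients and contains $z+z^2$, we have $|Q_*(z)|\le Q_*(|z|)-\psi^2/C$. Every other $Q_l$ satisfies $|Q_l(z)|\le Q_l(|z|)+C\psi^2$. The constant $C$ is independent of $D'$, because the only $Q_l$ with negative coefficients are combinations of the $W_i$.

For large $D'$ the loss in the term $Q_*$ outweighs the other errors. Thus $1\le\sum Q_l(|z|)|z|^{-d_l}-\psi^2/C'$, which forces $z=\mu$. ∎

Identify $\mathbb Z^d$ with $\mathbb Z[z]/(\mathcal P)$ through the basis $z^{d-1},1,z,\dots,z^{d-2}$, and set
$$\Omega=(\omega,\alpha)=(\zeta^{d-1},1,\zeta,\dots,\zeta^{d-2}).$$
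Then $k\cdot\Omega=k(\zeta)$. The norm of $k(\zeta)$ is a non-zero integer when $k\ne0$, which gives the Diophantine condition of Theorem 3.1. By Lagrange interpolation, the $x$-component of $k$ is
$$k_x=\sum_{\mathcal P(\xi)=0}k(\xi)/\mathcal P'(\xi). \tag{4.6}$$

The element $z$ is invertible modulo $\mathcal P$. By (4.2) and the definition of $\mathcal P$, there is a unique $\mathbb Z[z,z^{-1}]$-linear map $\pi:F\to\mathbb Z^d$ with
$$\pi(c)=1,\qquad\pi\circ M=\pi\circ\Delta. \tag{4.7}$$
So the resonance $M\gamma$ and the slow wave $z^{L_\gamma}\gamma$ are the same Fourier mode.

Put $\delta(v)=\pi(v)(\zeta)$ and $m(v)=\pi(v)(\mu)$. By (4.2) and (4.7), words supported on non-negative sites satisfy
$$|\delta(v)-\bar\delta(v)|\le C\lambda^{-2L}|v|. \tag{4.8}$$
As $L\to\infty$, $m(v)$ tends to a limit $\bar m(v)$, determined by
$$\bar m(c)=1,\qquad\bar m(zv)=\bar m(v),\qquad\bar m(\gamma)=e^{-\sigma g_\gamma}\bar m(M\gamma).$$
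These formulas make sense for every $\eta\in[0,1]$. By induction on $i$, each $\bar m(a_i)$ is positive and exponentially small in $D'$, and
$$\bar m(e_i)=e^{-\sigma(D+\eta)}(D_i+o(1)).$$

### 4.5. The amplitude equations

Use $\bar\delta$ and $\bar m$ as frequencies and wave numbers. By Corollary 4.4, each $M\gamma$ is an admissible list. For $\gamma\ne c$, let $T_\gamma$ be its tree coefficient multiplied by $\lambda^{-2\sum j_i}$, and also by $\lambda^{2j_0}$ if $\gamma=a_1$. Let $T_c=T(\hat u_1,\dots,\hat u_4)$. With $X_{-\gamma}=\overline{X_\gamma}$, the *amplitude equations* are
$$\begin{aligned}
X_{\gamma,n+L_\gamma}&=T_\gamma\prod_iX_{\gamma_i,n+j_i}\qquad(\gamma\ne c),\\
X_{c,n+L_c}&=X_{\hat u_0,n}+T_c\prod_{i=1}^4X_{\hat u_i,n}.
\end{aligned} \tag{4.9}$$

Substitute the equations for $\hat u_0,\dots,\hat u_4$ into the last line. Its right side becomes
$$\mathcal G(Z)=A_1Z+A_3Z|Z|^2,\qquad Z=\prod_{i\ne r-3}X_{e_i},$$
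where $A_1=T_{\hat u_0}$ and $A_3=T_c\prod_1^4T_{\hat u_i}$.

As $D$ and then $D'$ grow, the lists involved approach those of Lemma 4.2, up to a positive scaling of the wave numbers. So $A_1A_3<0$ and all $T_{\hat u_i}$ are non-zero. Put $Z_*=|A_1/3A_3|^{1/2}$ and $X_c^*=\frac23|A_1|Z_*$. Then
$$|\mathcal G(Z)|=\tfrac12X_c^*\,|3t-t^3|,\qquad t=|Z|/Z_*. \tag{4.10}$$

Because $U$ is triangular, the first line of (4.9) has no circular dependence. Starting from $X_c^*$, we can therefore define successively $X_\gamma^*=|T_\gamma|\prod X^*_{\gamma_i}$. In the same way we define integers $n_c=1$ and $n_\gamma=1+\sum n_{\gamma_i}$. The signs of the $\gamma_i$ are ignored in both definitions.

The cubic in (4.10) has a critical point at $t=1$. So we can fix $\tau>0$ with $n_{\hat u_0}\tau<1/3$ such that
$$|\log t|\le n_{\hat u_0}\tau\quad\Longrightarrow\quad\tfrac12|3t-t^3|\ge e^{-\tau/4}. \tag{4.11}$$

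**Lemma 4.6 (Tuning).** *For large $D'$, all $X_\gamma^*$ are positive, and there are $j_0\in\mathbb Z$ and a rational $\eta\in[0,1]$ such that*
$$\Theta:=\log\Big(Z_*^{-1}\prod_{i\ne r-3}X^*_{e_i}\Big)\quad\text{satisfies}\quad|\Theta|\le\tau.$$

*Proof.* We follow the dependence on $\eta$ as $D'\to\infty$. The list $u_0$ has $r-1$ members, and $u_1,\dots,u_4$ have $3(r-1)$ in total. By the homogeneity in (T1), $X_c^*$ equals $(1+o(1))e^{\sigma(2(D+\eta)+3g)}$ times a factor independent of $\eta$. The exponent is $\sigma(2G_*+2)$. By (4.5),
$$\log X_c^*=2\sigma+\text{const}+o(1).$$

In $T_{e_i}$, consider the trees in which every $a_j$ is a leaf. They all have the same sign. Every other tree carries an additional factor $\bar m(a_j)$, which is exponentially small in $D'$, and its denominators are at least $\lambda^{-C}$. Hence $|T_{e_i}|$ equals
$$(1+o(1))\prod_j\bar m(a_j)^{|(U^{-1})_{ij}|}$$
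times a positive factor independent of $\eta$.

By (T1), each $T_{a_i}$ is non-zero. The coefficient $T_{a_1}$ is independent of $\eta$. For $i\ge2$, both $\log|T_{a_i}|$ and $\log\bar m(a_i)$ vary by $O(D')$ as $\eta$ varies. Finally $\bar m(a_1)=(\lambda+1)e^{-\sigma g_{a_1}}$.

Let $N_1\ge1$ be the exponent of $X^*_{a_1}$ in the product defining $\Theta$. It depends only on $U$. The number $X^*_{a_1}=|T_{a_1}|(X_c^*)^{\lambda+1}$ always occurs multiplied by $\bar m(a_1)$. Therefore
$$\Theta=N_1\big(2j_0\log\lambda+\lambda\sigma\big)+\text{const}+o(\lambda).$$
By (4.5), $\sigma(0)-\sigma(1)$ has a positive limit. So for $j_0=0$ the continuous function $\Theta(\eta)$ covers an interval longer than $2N_1\log\lambda$. Changing $j_0$ by one changes $\Theta$ by exactly that amount. Hence $\Theta$ has a zero for some $j_0$, and we take a rational $\eta$ nearby. ∎

## 5. Proof of the main theorem

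All parameters except $L$ are now fixed. Constants are independent of $L$ and of the step of the iteration, and $o(1)$ refers to $L\to\infty$. Put
$$\Lambda=\mu/\zeta,\qquad\varepsilon=|\Lambda|^{-2L},\qquad\Gamma=e^{\sqrt L},\qquad\varepsilon_*=\varepsilon\Gamma^{20},\qquad p_0=\Gamma^{-2}.$$
Any fixed power of $\Gamma$ is $\varepsilon^{-o(1)}$. The values of $\nu$ lie in $Q^{-1}\mathbb Z$ for some integer $Q$. We fix a sufficiently small constant $\beta>0$.

### 5.1. The renormalization scheme

A *system at level $n$* is
$$\dot\phi=\Omega_n+\partial_pH\,\mathbf m_n,\qquad\dot p=-\mathbf m_n\cdot\partial_\phi H,\qquad H=\tfrac12p^2+f,$$
where $\Omega_n=\zeta^{-n}\Omega$ and $\mathbf m_n=\mathcal P'(\mu)\mu^{-n}(1,0,\dots,0)$. System (2.1) takes this form with time $\zeta^nt$, momentum $(p-\omega)/\kappa_n$ and $f=sV/\kappa_n^2$, where $\kappa_n=\mathcal P'(\mu)\Lambda^{-n}$. One passes from level $n$ to level $n+1$ by multiplying time by $\zeta$, momentum by $\Lambda$ and $H$ by $\Lambda^2$.

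We write $f=\sum f_{v,k}\,p^k[v]$, where $v$ runs over the words supported in $[0,2d]$. The symbols satisfy $[v][v']=[v+v']$. At level $n$, the symbol $[v]$ represents the Fourier mode $z^n\pi(v)$.

The derivatives $\partial_\Omega$ and $\partial_m$ along $\Omega_n$ and $\mathbf m_n$ multiply $[v]$ by $\mathrm i\delta(v)$ and $\mathrm im_n(v)$. By (4.6) and Lemma 4.5, $m_n(v)\to m(v)$. We only use levels $n\ge n_0$, with $n_0$ so large that $|m_n(v)-m(v)|\le|v|/L$. Since $\mu^{2d}$ is bounded, $|m_n(v)|\le C|v|$. The Poisson bracket is $\{f,\chi\}=\partial_mf\,\partial_p\chi-\partial_pf\,\partial_m\chi$.

Let $j_-(v)$ and $j_+(v)$ be the first and last sites of $v$. Define $\mathcal W(0)=1$ and
$$\mathcal W(v)=\varepsilon_*^{-\nu(v)}\,|\Lambda|^{(2-\beta)j_+(v)+\beta j_-(v)}\exp\sum_j(1+j/L)|v(j)|.$$
Our norms are
$$\|f\|_\varsigma=\sum|f_{v,k}|\,p_0^k\,\mathcal W(v)\,e^{-\varsigma(|v|+k)},\qquad\|f\|=\|f\|_0.$$

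The function $\mathcal W(v)e^{-|v|}$ is submultiplicative. The only point to check is that $j_-(v+v')$ may exceed $\min(j_-(v),j_-(v'))$. In that case the first sites cancel. By (N2) we gain $\varepsilon_*^2$, which outweighs $|\Lambda|^{2\beta d}$.

If $v\ne0$ and $v(0)=0$, the change of level is a contraction:
$$\Lambda^2\,\mathcal W(z^{-1}v)=e^{-|v|/L}\,\mathcal W(v). \tag{5.1}$$
So we must remove the terms with $v(0)\ne0$. Let $\Pi$ be the projection onto the terms satisfying
$$v(0)\ne0,\qquad|\delta(v)|\ge(|v|+k)/\Gamma.$$
These will be eliminated by a canonical transformation. The remaining terms with $v(0)\ne0$ will be relabelled by means of (4.7).

**Lemma 5.1 (Elimination).** *Let $\|f\|\le\Gamma^{-19}$ and $\varsigma=1/(2L)$. There is a composition of Lie transforms, with generators $\chi_i$ in the range of $\Pi$, that takes $f$ to $f^+$ with*
$$\Pi f^+=0,\qquad\|f^+-f\|_\varsigma\le C\|\Pi f\|,\qquad\sum_i\|\chi_i\|_\varsigma\le C\Gamma\|\Pi f\|.$$
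*The construction is holomorphic in $f$ and preserves reality. The same statement holds, with the same construction, for any weight $\mathcal V$ such that $\mathcal V(v)e^{-|v|}$ is submultiplicative and at least $1$.*

*Proof.* On the range of $\Pi$, the operator $\partial_\Omega^{-1}$ multiplies each term by at most $\Gamma/(|v|+k)$. It thus gains one derivative in both variables. After decreasing the width by $1/(4L)$, to bound the derivatives of $f$, the operator
$$\partial_\Omega\chi\longmapsto p\,\partial_m\chi-\{f,\chi\}$$
has norm at most $Cp_0\Gamma+CL\Gamma p_0^{-1}\|f\|\le C/\Gamma$. A Neumann series gives $\chi$ such that $f'=\{f,\chi\}-\partial_\Omega\chi-p\,\partial_m\chi$ satisfies
$$\Pi(f+f')=0,\qquad\|f'\|\le C\|\Pi f\|,\qquad\|\chi\|\le C\Gamma\|\Pi f\|$$
at that width.

The Lie transform of $\chi$ replaces $f$ by $f+f'+\sum_{j\ge1}\mathrm{ad}_\chi^jf'/(j+1)!$, where $\mathrm{ad}_\chi=\{\cdot,\chi\}$. After a further loss $\varsigma'$ of width, the Cauchy estimates bound the last sum by $C\Gamma^3\varsigma'^{-2}\|\Pi f\|^2$. Repeat with $\varsigma'=2^{-i}/(8L)$. The errors decrease quadratically, so the increments of $f$ and of its derivatives are summable. Only submultiplicativity of the weight was used. ∎

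**Lemma 5.2 (Relabelling).** *Suppose that $v(0)\ne0$, that $|\delta(v)|<(|v|+k)/\Gamma$, and that $v\ne\pm M\gamma$ for every atom $\gamma$. Then there is a word $v^\sharp$ supported in $[1,2d]$ with $\pi(v^\sharp)=\pi(v)$ and*
$$\Lambda^2\,\mathcal W(z^{-1}v^\sharp)\le\varepsilon^{\beta/2}\,e^{k-|v|/(2L)}\,\mathcal W(v).$$

*Proof.* Split $v=v'+v''$ into the sites $<J$ and $\ge J$, where $1\le J\le\log^2L$ is chosen below. Since $\bar\delta(v')\in\lambda^{-J-R}\mathbb Z$, there is a clock word $v^\circ$ supported in $[1,J+R]$ with $\bar\delta(v^\circ)=\bar\delta(v')$. Then $v'-v^\circ=My$ with $y\ne0$. Put
$$v^\sharp=\Delta y+v^\circ+v''.$$

Let $\iota=1$ if $y$ is a signed translate of an atom or if $v$ is non-zero somewhere in $[J,J+R)$. Let $\iota=0$ otherwise. Lemma 4.3, (N1) and (N3) give
$$\nu(v^\sharp)\le\nu(v)-g(y)-\vartheta|y|+2|v^\circ|+C\iota.$$
Moreover $j_+(v^\sharp)\le j_+(v)+g(y)L+CJ$, $j_-(v^\sharp)\le2d$ and $|v'|\le C|y|+|v^\circ|$. For small $\beta$, there is therefore a constant $\vartheta_1>0$, independent of $\beta$, such that
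$$\log\frac{\Lambda^2\mathcal W(z^{-1}v^\sharp)}{\mathcal W(v)}\le-\Big(\vartheta_1|v'|-C(|v^\circ|+\iota)\Big)\log\frac1\varepsilon-\frac{|v|}L+CJ. \tag{5.2}$$
By (4.8) we also have
$$|\bar\delta(v')|\le\frac{2(|v|+k)}\Gamma+C\sum_{j\ge J}\lambda^{-j}|v(j)|. \tag{5.3}$$

*Case 1: $|v|+k\ge L^3$.* Take $J=\lfloor\log^2L\rfloor$, so that $|\bar\delta(v')|\le(|v|+k)L^{-10}$. Expansion in base $\lambda$ gives a word $v^\circ$ with
$$|v^\circ|\le\lambda(|v|+k)L^{-10}+\lambda(J+R).$$
The positive terms of (5.2), together with $\frac\beta2\log\frac1\varepsilon$, then add up to at most $(|v|+k)/(2L)$. This proves the estimate.

*Case 2: $|v|+k<L^3$.* Fix a small constant $\kappa>0$. Choose $J\ge1$ to maximize $e^{-\kappa J}\sum_{j<J}|v(j)|$. Comparison with $J=1$ gives $J=O(\log L)$. Maximality gives
$$|v(j)|\le\big(e^{\kappa(j+1-J)}-1\big)|v'|\qquad(j\ge J).$$
Take $v^\circ$ to be a multiple of $z^{J+R}c$. By (5.3),
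$$|v^\circ|+\sum_{J\le j<J+R}|v(j)|\le C\kappa|v'|,$$
with $C$ independent of $\kappa$. The left side is an integer. If it is non-zero, then $|v^\circ|+\iota\le2C\kappa|v'|$, and (5.2) gives the estimate for small $\kappa$ and $\beta$. The same is true if it is zero and $\iota=0$.

There remains the case $v^\circ=0$ and $v'=\pm M\gamma$, with $v$ vanishing on $[J,J+R)$. By hypothesis $v''\ne0$. We have $\nu(v^\sharp)\le\nu(v)-g_\gamma$. If a whole site cancels in $v^\sharp=\pm z^{L_\gamma}\gamma+v''$, we gain $\varepsilon_*^2$ by (N2), which suffices. Otherwise
$$(2-\beta)j_+(v^\sharp)+\beta j_-(v^\sharp)\le(2-\beta)\big(j_+(v)+L_\gamma\big).$$
The ratio of the weights is then at most $\Gamma^C\varepsilon^{\beta g_\gamma/2}e^{-|v|/L}$. This suffices, since $g_\gamma\ge2$. ∎

We choose $v^\sharp$ to be odd in $v$, so that reality is preserved.

### 5.2. One step of the iterative procedure

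We say that $f$ is *prepared at level $n$* if $f=f^{\rm m}+f^{\rm r}$, where
$$f^{\rm m}=\sum_{\text{atoms }\gamma}\ \sum_{0\le j<L_\gamma}\varepsilon^{w(\gamma)}\Lambda^{-2j}\,X_{\gamma,n+j}(\Lambda^{j-L_\gamma}p)\,[z^j\gamma]+\text{c.c.},$$
and the following conditions hold.

- Each $X_{\gamma,j}$ is a power series whose non-constant part has $\ell^1$ norm at most $1$ at radius $p_0/2$.
- The remainder satisfies $\|f^{\rm r}\|\le\varepsilon^{\beta/4}$, and it has no terms $p^k[0]$ with $k\le2$.

The numbers $X_{\gamma,j}(0)$ are the *amplitudes*. We also denote them by $X_{\gamma,j}$.

**Lemma 5.3 (Iterative Lemma).** *Fix $C_2$ and let $L$ be large. Let $f$ be prepared at level $n$, with amplitudes bounded by $C_2$. Then there is a map $\Psi_n$ of $\mathbb T^d\times\{|p|<p_0/2\}$ into itself that takes the solutions of a prepared system at level $n+1$ to solutions of the given system. It has the following properties.*

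*(a) The functions $X_{\gamma,j}$ with $j>n$ are kept. The new amplitudes $X_{\gamma,n+L_\gamma}$ satisfy (4.9) up to errors $o(1)$.*

*(b) We have $\Psi_n(\phi,p)=\Phi_n\big(\phi,(p_*+p/a)/\Lambda\big)$, where $p_*$ and $a-1$ are $o(p_0)$. The map $\Phi_n$ moves $\phi$ only along $\mathbf m_n$. On each strip $\{(\phi+t\mathbf m_n,p)\}$ it is $\varepsilon^{0.9}$-close to the identity in $C^2$, in the coordinates $(t,p)$.*

*(c) The displacement of $t$ under $\Phi_n$ is $\varepsilon\,\mathrm{Re}\big(\Xi_n(p)[c]\big)+O(\varepsilon^{1.8})$, where $|\Xi_n|=2|X_{c,n}|+o(1)$.*

*Proof.* There are $O(L)$ terms in $f^{\rm m}$, each of norm $O(\Gamma^{-20})$. So Lemma 5.1 applies. Let $\Phi_n$ be the resulting transformation.

*Step 1: Control of the terms with $v(0)=0$.* Apply Lemma 5.1 with the weight
$$\mathcal V(v)=e^{|v(0)|}\,\mathcal W(v-v(0)).$$
It equals $\mathcal W(v)$ if $v(0)=0$. Otherwise it is at most $\varepsilon^{1/2}\mathcal W(v)$, by (N2). Hence the terms of $f^+-f$ with $v(0)=0$ have total norm at most $\varepsilon^{1/2}$.

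*Step 2: Computation of the new amplitudes.* Let $v=M\gamma$. In computing its coefficient in $f^+$ we may drop $f^{\rm r}$. We may also replace the functions $X$ at the sites $j<R$ by their values at $0$, since their arguments contain the factor $\Lambda^{j-L_\gamma}$. By holomorphic dependence and the Cauchy estimate, this changes the coefficient by at most $\Gamma^C\varepsilon^{\nu(v)+\beta/4}$.

Now multiply each term $[v']$ of $f$ by $\mathsf t^{Q\nu(v')}$. For $|\mathsf t|^Q\le1/\varepsilon_*$, Lemma 5.1 applies with the weight $e^{|v'|}$. The coefficient of $[v]$ is thus holomorphic and bounded on this disc. By subadditivity it vanishes to order $Q\nu(v)$ at the origin. At $\mathsf t=1$ it therefore equals its Taylor coefficient of that order, up to $O(\varepsilon_*^{\nu(v)+1/Q})$.

This Taylor coefficient involves only products of parts of $v$. By Corollary 4.4, it is obtained by a finite computation in the algebra of Section 2.3. The divisors are bounded away from zero, so the result is $O(\varepsilon^{\nu(v)})$ on a disc in $p$ whose radius is independent of $L$.

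At $p=0$ we may replace $\delta$ and $m_n$ by $\bar\delta$ and $\bar m$, with an error $o(\varepsilon^{\nu(v)})$. Lemma 2.2 then applies, the marked waves being those at site $0$.

By (4.7) we may relabel $[M\gamma]$ as $[z^{L_\gamma}\gamma]$. We define $X_{\gamma,n+L_\gamma}(p)$ by writing the exact coefficient as $\varepsilon^{w(\gamma)}\Lambda^{-2L_\gamma}X_{\gamma,n+L_\gamma}(p)$. Since
$$\varepsilon^{\nu(M\gamma)}=\varepsilon^{w(\gamma)}\Lambda^{-2g_\gamma L},$$
we obtain (a). The non-constant part of the new function is $o(1)$ at radius $p_0/2$.

*Step 3: Control of the new remainder.* Relabel every other term with $v(0)\ne0$ by Lemma 5.2, and pass to level $n+1$. The main terms take exactly the required form.

By (5.1), the surviving part of the old remainder contracts by $e^{-1/L}$. This includes its terms $p^k[0]$, because $k\ge3$. The terms coming from Step 1 and from Lemma 5.2 have total norm $O(\varepsilon^{\beta/2})$. The scaling of $p$ contributes $|\Lambda|^{-k}$, so all these bounds hold even with $2p_0$ in place of $p_0$.

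The coefficient of $[0]$ in the Hamiltonian now has a critical point $p_*$ and a second derivative $a$ there. Both $p_*$ and $a-1$ are $O(\Gamma^C\varepsilon^{\beta/2})$. Substitute $p_*+p/a$ for $p$, multiply the Hamiltonian by $a$, and drop the constant. This preserves the form of the equations and removes the unwanted terms $p^k[0]$ with $k\le2$. The new remainder has norm at most
$$e^{-1/L}\varepsilon^{\beta/4}+\Gamma^C\varepsilon^{\beta/2}\le\varepsilon^{\beta/4}.$$

*Step 4: Control of the transformation.* Every non-zero word has $\nu\ge1$. So the generators are $O(\varepsilon_*)$ as analytic functions, and the Cauchy estimates give (b).

The only words in the range of $\Pi$ with $\nu<2$ are $\pm c$. As in Step 2, the coefficient of $[c]$ in $\sum\chi_i$ is
$$\frac{\varepsilon X_{c,n}}{\mathrm i\,(1+m_n(c)p)}+O(\Gamma^C\varepsilon^{1+\beta/4}).$$
Differentiating in $p$ gives (c). ∎

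### 5.3. Convergence of the iterative process

*Proof of Theorem 3.1.*

*Step 1: The trapping region.* Let $\mathcal Y_j=X_{\hat u_0,j}+T_c\prod_1^4X_{\hat u_i,j}$. For the amplitudes present in a prepared system, consider the upper bounds
$$|X_{\gamma,j}|\le X_\gamma^*e^{n_\gamma\tau},\qquad|\mathcal Y_j|\le X_c^*e^{\tau/2}, \tag{5.4}$$
and the lower bounds
$$|X_{\gamma,j}|\ge X_\gamma^*e^{-n_\gamma\tau}\quad(\gamma\ne\hat u_0,\hat u_3,\hat u_4),\qquad|\mathcal Y_j|\ge X_c^*e^{-\tau/2}. \tag{5.5}$$
We claim that, for large $L$, the Iterative Lemma preserves (5.4). It also preserves (5.4) and (5.5) taken together.

For $\gamma\ne c$, the definition of $n_\gamma$ leaves a margin $e^{\pm\tau}$, which absorbs the error $o(1)$. The new clock amplitude is $\mathcal Y_n+o(1)$. The three atoms excluded from (5.5) enter (4.9) only through $\mathcal Y_n$.

The new value of $\mathcal Y$ is $\mathcal G(Z)+o(1)$, where $Z=\prod_{i\ne r-3}X_{e_i,n}$. Under (5.4), Lemma 4.6 gives $|Z|\le Z_*e^{n_{\hat u_0}\tau}\le2Z_*$, so $|\mathcal G(Z)|\le X_c^*$ by (4.10). If (5.5) also holds, then (4.11) gives $|\mathcal G(Z)|\ge X_c^*e^{-\tau/4}$. This proves the claim.

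*Step 2: The open set.* At level $n_0$, take the constant amplitudes $X_{\hat u_0}=X_c^*$ and $X_{\hat u_3}=X_{\hat u_4}=0$, with $X_\gamma=X_\gamma^*$ for the other atoms. Let $V_0=\kappa_{n_0}^2f^{\rm m}$. This is a real trigonometric polynomial.

Every Fourier mode $k$ can be written as $z^{n_0}\pi(v)$, where $v$ is a clock word supported in $[0,d)$ that depends linearly on $k$. So $\mathcal W(v)\le e^{\rho|k|}$ for some $\rho$. Hence there is a ball $\mathcal U$ around $V_0$ in $\mathcal A_\rho$ on which $\|(V-V_0)/\kappa_{n_0}^2\|\le\varepsilon^{\beta/4}$. The mean of $V$ is irrelevant and is dropped.

For $V\in\mathcal U$ and $s\in[0,1]$, the potential $sV$ gives a prepared system satisfying (5.4). If $sV\in\mathcal U$, it gives one that also satisfies (5.5). In both cases the iteration continues for ever.

*Step 3: The invariant torus.* We have $\mathbf m_{n+1}=\mathbf m_n/\mu$ and $\mu-1\sim\sigma/L\gg\varepsilon^{0.9}$. By Lemma 5.3(b), each $\Psi_n$ is injective and contracts the strips by at least $\mu^{-1/2}$, in the coordinates $(t,p)$ of the respective levels. Therefore
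$$K_n(\phi)=\lim_{j\to\infty}\Psi_n\circ\dots\circ\Psi_j(\phi,0)=\big(\phi+\xi_n(\phi)\mathbf m_n,\ \mathsf p_n(\phi)\big)$$
exists uniformly. It satisfies $K_n=\Psi_n\circ K_{n+1}$, $|\xi_n|\le CL\varepsilon^{0.9}$ and $\operatorname{osc}\mathsf p_n\le C\varepsilon^{0.9}$.

An original time $t$ corresponds to the time $\zeta^jt$ at level $j$. In that time the point $(\phi,0)$ moves to
$$\big(\phi+\Omega t+O(\zeta^jt)\,\mathbf m_j,\ O(\zeta^jt)\big).$$
Letting $j\to\infty$ shows that $K_{n_0}$, written in the original variables, is an invariant torus $K$ of frequency $\Omega$.

The map $K_{n_0}$ is injective, because the $\Psi_n$ are injective and $\xi_n\mathbf m_n\to0$. Each $\Psi_n$ preserves the family of chords of slope at most $C\varepsilon^{0.9}$ in a strip, and it preserves their horizontal orientation. So $K_x$ is increasing in $\theta$, and the torus is a continuous graph that is Lipschitz in $x$. With Lemma 2.1, this proves (1).

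For Diophantine $\Omega$ and analytic $V$, the classical KAM theorem gives an analytic invariant torus of frequency $\Omega$ when $s$ is small; see [Mo], and [CHP] for an a-posteriori formulation. Uniqueness gives (2).

*Step 4: Singularity of the conjugacy.* For $s$ close to $1$ we have $sV\in\mathcal U$, so (5.5) holds at every level. Let $\mathrm e_j(\phi)$ be the character of the mode $z^j$. These characters and their conjugates are all distinct. Lemma 5.3(b) and (c) give
$$\xi_n=\varepsilon\sum_{j\ge n}\mu^{n-j}\,\mathrm{Re}(\Xi_j\mathrm e_j)+O(\varepsilon^{1.7}),$$
where the $\Xi_j$ are now constants with $C^{-1}\le|\Xi_j|\le C$.

Choose $j_1$ so that $\mathsf d=\mu^{-j_1}\in[\varepsilon^{1/2},2\varepsilon^{1/2}]$. Consider the three points $K_n(\phi)$ and $K_n(\phi\pm\mathsf d\,\mathbf m_n)$. Their two horizontal gaps are $\mathsf d(1+o(1))$. The difference of the gaps, divided by $\mathsf d$, is
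$$\varepsilon\sum_{j\ge n}\mu^{n+j_1-j}\Big(2\cos\big(\mu^{j-n-j_1}m_j(c)\big)-2\Big)\mathrm{Re}(\Xi_j\mathrm e_j)+O(\varepsilon^{1.2}).$$
This function is bounded by $CL\varepsilon$. Its Fourier coefficient at $\mathrm e_{n+j_1}$ is at least $\varepsilon/C$ in modulus. Hence the logarithm of the ratio of the gaps is at least $\varepsilon/C$ in modulus, on a set of $\phi$ of measure at least $1/(CL)$.

Apply $\Psi_{n-1},\dots,\Psi_{n_0}$ to the three points. At any stage, let $\mathsf g$ be the total gap and let $\mathsf k$ be the absolute difference of the two chord slopes. By the $C^2$ bound, one application has three effects:

- it changes the logarithm of the ratio by at most $C\varepsilon^{0.9}(\mathsf g+\mathsf k)$;
- it multiplies $\mathsf g$ by at most $\mu^{-1/2}$;
- it replaces $\mathsf k$ by at most $\mathsf k/2+C\varepsilon^{0.9}\mathsf g$.

Initially $\mathsf g=O(\varepsilon^{1/2})$ and $\mathsf k=O(\varepsilon^{0.9})$. So the total change is $O(L\varepsilon^{1.4})=o(\varepsilon)$.

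Thus, with $\theta_n=\mathsf d\,|\mathbf m_n|\to0$,
$$\left|\log\frac{K_x(\theta+\theta_n,\varphi)-K_x(\theta,\varphi)}{K_x(\theta,\varphi)-K_x(\theta-\theta_n,\varphi)}\right|\ge\frac\varepsilon C$$
on sets whose measure is bounded below independently of $n$. The left side tends to zero wherever $\partial_\theta K_x$ exists and is positive. By monotonicity the derivative exists almost everywhere, so it vanishes on a set of positive measure.

The flow on the invariant graph is bi-Lipschitz in $x$. Hence the set $\{\partial_\theta K_x=0\}$ is invariant under the linear flow. By ergodicity it has full measure, which proves (3). ∎

## Appendix A. Order of the constants

Each row is chosen after the rows above it.

| constants | requirement |
|---|---|
| $r$, $h_i$ | the signs in Lemma 4.2 |
| $C_0$ | absorbs the overlaps in Lemma 4.3 |
| $w_0$ | $w(a_j)\ge w_0$, and $\langle\cdot\rangle$ is the smaller of the two norms |
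| $N$ | Lemma 4.1 |
| $C_1$ | exceeds the non-clock weight of every $M\gamma$; Step 1 of Lemma 4.3 |
| $D$, $W_i$ | Step 2 of Lemma 4.3; all $D_i/D$ close to $1$ |
| $D'$, $\lambda$, $W_i'$, $R$ | Lemmas 4.3, 4.5 and 4.6, uniformly in $\eta$ |
| $\tau$ | inequality (4.11) |
| $j_0$, $\eta$ | Lemma 4.6 |
| $\kappa$, $\beta$, $C_2$ | Lemmas 5.2 and 5.3; the bounds (5.4) |
| $L$, hence $\ell$ and $\Omega$ | all errors $o(1)$ in Section 5 |
| $n_0$, $\rho$, $\mathcal U$ | Section 5.1 and Step 2 of Section 5.3 |
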